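\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Principal subspaces and Kac polynomials]{Combinatorial bases of principal subspaces for symmetrizable Cartan matrices and Kac polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
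We construct quasi-particle bases of level $k$ principal subspaces for every symmetrizable generalized Cartan matrix. Letting $k\to\infty$, we show that the Kac polynomials of a quiver without loops are the graded multiplicities of an explicit vertex Lie algebra modulo translations, and we find defining relations for this algebra. This gives an elementary proof of both of Kac's conjectures for such quivers. For valued quivers we prove the constant term conjecture and a positivity theorem.
\end{abstract}

\maketitle

\section{Introduction}

Feigin and Stoyanovsky \cite{FS} attached to a standard module for an affine Lie algebra its principal subspace, which is generated from a highest weight vector by the currents of the positive roots. Georgiev \cite{G} constructed quasi-particle bases of these spaces in type $A$ and read off fermionic character formulas; see \cite{BK} for other untwisted types. The twisted theory began in \cite{CLM}. Butorac and Sadowski \cite{BS} found bases and characters for the highest weights $k\Lambda_0$ in types $A_{2l-1}^{(2)}$, $D_l^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$, and Takenaka \cite{T} treated $A_{2l}^{(2)}$. In these works the underlying Cartan matrix has finite type. For more general lattices, bases were found at level one in \cite{R2}, \cite{MP} and \cite{PSW}.

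The fermionic sums make sense for any symmetrizable Cartan matrix (cf.\ \cite{FFJMM}). In finite type they tend, as $k\to\infty$, to a product over the positive roots. For a general symmetric matrix the limit is Hua's series \cite{Hua} (see also \cite{Mo}), whose product expansion involves Kac polynomials. The Kac polynomial $A_\beta(q)$ of a quiver counts its absolutely indecomposable representations of dimension $\beta$ over $\FF_q$. Kac \cite{K1} conjectured that its coefficients are nonnegative and that, in the absence of loops, $A_\beta(0)$ is a root multiplicity of the associated Kac--Moody algebra. Both conjectures were proved using the cohomology of quiver varieties: for indivisible $\beta$ in \cite{CV}, and in general in \cite{Ha} and \cite{HLR}. A Lie algebra whose graded multiplicities are the Kac polynomials is also known. It is the BPS Lie algebra, defined by vanishing cycle cohomology \cite{DM}, \cite{Da}.

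In this paper we extend the bases of \cite{G} and \cite{BS} to all symmetrizable Cartan matrices, and we show that they produce such a Lie algebra by elementary means. To a symmetrizable matrix $C$ with symmetrizer $(d_i)$ we attach twisted vertex operators $X_i(z)$, one for each simple root $\alpha_i$, acting on a Fock space $V$ with vacuum $\one$. Let $\fL$ be the Lie algebra generated by their coefficients, and put
\[
\cL=\fL\cdot\one\subset V,\qquad W_k=U(\fL)\cdot\one^{\otimes k}\subset V^{\otimes k}.
\]
We call $W_k$ the principal subspace of level $k$. Both spaces are graded by the root lattice and by degree. Write $\la\alpha_i,\alpha_j\ra=d_iC_{ij}$, and for $\gamma=\sum n_i\alpha_i$ put $(t)_\gamma=\prod_i\prod_{r=1}^{n_i}(1-t^{d_ir})$.

\begin{thm}\label{A}
The space $W_k$ has the quasi-particle basis \eqref{B}, and
\begin{equation}\label{Psi}
\ch W_k=\Psi_k(C;y,t):=\sum_{\beta_1\ge\cdots\ge\beta_k\ge\beta_{k+1}=0}\ \prod_{s=1}^k\frac{t^{\la\beta_s,\beta_s\ra/2}\,y^{\beta_s}}{(t)_{\beta_s-\beta_{s+1}}}.
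\end{equation}
Moreover, $\Psi_\infty:=\lim_{k\to\infty}\Psi_k=\prod_{\beta,n}(1-t^ny^\beta)^{-\dim\cL_{\beta,n}}$.
\end{thm}

Suppose that $C$ comes from a quiver with $N_{ij}$ arrows between $i$ and $j$. Then $V$ is a lattice vertex algebra, with translation operator $\partial$, and $\cL$ is the vertex Lie algebra (Lie conformal algebra) generated by the vectors $e^{\alpha_i}$. Hence $\fB=\cL/\partial\cL$ is a Lie algebra. Let $\fB_{\beta,j}$ be its component of weight $\beta$ and degree $1-j$. Our main theorem is the following.

\begin{thm}\label{main}
For every quiver without loops and every dimension vector $\beta=\sum n_i\alpha_i\neq0$:
\begin{itemize}
\item[(a)] $A_\beta(q)=\sum_{j\ge0}\dim\fB_{\beta,j}\,q^j$.
\item[(b)] $\bigoplus_\beta\fB_{\beta,0}$ is the positive part $\mathfrak n$ of the Kac--Moody algebra $\mathfrak g(C)$.
\item[(c)] $\cL$ is the vertex Lie algebra with generators $x_i$ and relations
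\begin{equation}\label{pres}
x_{i(r)}x_i=0\quad(r\ge0),\qquad
\sum_{\substack{r_1+\cdots+r_n=s\\ r_1,\dots,r_n\ge0}}x_{i(r_1)}\cdots x_{i(r_n)}x_j=0,
\end{equation}
the latter for all $i\ne j$, $n\ge1$ and $s\ge0$ with $n+s>N_{ij}$.
\item[(d)] $t^{1-\la\beta,\beta\ra/2}A_\beta(t^{-1})$ is the Hilbert series of a graded commutative algebra, and it is coefficientwise at most $(1-t)/(t)_\beta$.
\end{itemize}
\end{thm}

Part (c) determines the size of the Lie algebra defined by the classical limit of Drinfeld's relations. In affine type that algebra is the positive part of a toroidal algebra \cite{MRY}, \cite{E}.

\begin{cor}\label{drin}
For a graph without loops or multiple edges, let $\mathfrak t$ be the Lie algebra with generators $x_i(r)$, $r\in\ZZ$, and relations $[x_i(r),x_j(s)]=0$ for equal or nonadjacent $i,j$, and
\[
[x_i(r+1),x_j(s)]=[x_i(r),x_j(s+1)],\qquad [x_i(r),[x_i(r'),x_j(s)]]=0
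\]
for adjacent $i,j$. Then the component of $\mathfrak t$ of weight $\beta$ and of any given degree has dimension $A_\beta(1)$.
\end{cor}

For a general symmetrizable $C$, quivers are replaced by valued quivers, or species (see \cite{DX}, \cite{Hub} and Section~\ref{species}). For an indecomposable representation $X$, let $q_X$ be the cardinality of the field $\End X/\operatorname{rad}\End X$.

\begin{thm}\label{val}
Let $\mathcal S$ be an $\FF_q$-species of type $C$.
\begin{itemize}
\item[(a)] With $X$ running over the isomorphism classes of indecomposables,
\[
\prod_X\prod_{r\ge1}(1-q_X^{-r}y^{\dim X})^{-1}=\prod_{\beta,n}(1-q^{-n}y^\beta)^{-\dim\cL_{\beta,n}}.
\]
In particular, $\sum_{\dim X=\beta}(q_X-1)^{-1}=\sum_n\dim\cL_{\beta,n}\,q^{-n}$ for indivisible $\beta$.
\item[(b)] The polynomial $I_\beta(q)$ counting the indecomposables of dimension $\beta$ satisfies $I_\beta(0)=\dim\mathfrak g(C)_\beta$.
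\end{itemize}
\end{thm}

Part (b) is Kac's constant term conjecture for valued quivers. Part (a) replaces the positivity conjecture, whose literal analogue is false (Remark~\ref{example}).

The numerical consequences of Theorem~\ref{main}(a),(b) are the theorems of \cite{Ha} and \cite{HLR}, and for indivisible $\beta$ part (d) is closely related to Kirwan surjectivity \cite{MN}. To our knowledge the realization itself, its presentation, Corollary~\ref{drin} and Theorem~\ref{val} are new. We do not prove that $\fB$ is isomorphic to the BPS Lie algebra.

The proofs use several known ideas. The filtration of correlation functions by diagonals is from \cite{FS}. The use of tensor products of level one spaces to prove linear independence is from \cite{G} and \cite{BS}. The counting arguments follow \cite{Hua}. The idea that an enveloping algebra of a vertex Lie algebra explains positivity is due to Dotsenko, Feigin, Reineke and Mozgovoy \cite{DFR}, \cite{DoM}, who applied it to Donaldson--Thomas invariants by means of free vertex algebras.

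\section{Preliminaries}

\subsection{Cartan data}
Fix $I=\{1,\dots,l\}$, positive integers $d_i$, and nonnegative integers $g_{ij}$ for $i\ne j$. Put $d_{ij}=\operatorname{lcm}(d_i,d_j)$ and $N_{ij}=g_{ij}+g_{ji}$. On $Q=\bigoplus\ZZ\alpha_i$ define
\[
\la\alpha_i,\alpha_i\ra=2d_i,\qquad\la\alpha_i,\alpha_j\ra=-d_{ij}N_{ij}\quad(i\ne j).
\]
Then $C_{ij}=\la\alpha_i,\alpha_j\ra/d_i$ is a symmetrizable generalized Cartan matrix. Every such matrix, with any integral symmetrizer, arises in this way. We write $Q_+=\sum\ZZ_{\ge0}\alpha_i$, we write $\beta\ge\gamma$ if $\beta-\gamma\in Q_+$, and we denote the height of $\beta$ by $|\beta|$. By the \emph{symmetric case} we mean that all $d_i=1$. We then regard $g_{ij}$ as the number of arrows $i\to j$ in a quiver $\Gamma$.

\subsection{Twisted vertex operators}
The following is a coordinate form of the construction in \cite{L}. Let
\[
V=\CC[a_i(-n):i\in I,\ n\in d_i\ZZ_{>0}]\otimes\CC[Q],\qquad\one=1\otimes e^0 .
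\]
Give $a_i(-n)$ weight $0$ and degree $n$, and give $e^\gamma$ weight $\gamma$ and degree $\la\gamma,\gamma\ra/2$. For $n\in d_i\ZZ_{>0}$ put
\[
a_i(n)=n\sum_{j:\ d_j\mid n}\la\alpha_i,\alpha_j\ra\frac{\partial}{\partial a_j(-n)}.
\]
Let $\epsilon$ be bimultiplicative, with $\epsilon(\alpha_i,\alpha_i)=1$ and $\epsilon(\alpha_i,\alpha_j)=(-1)^{g_{ij}}$. Define
\[
X_i(z)=\exp\Big(\sum_n\frac{a_i(-n)}nz^n\Big)\exp\Big(-\sum_n\frac{a_i(n)}nz^{-n}\Big)E_i(z)=\sum_{m\in d_i\ZZ}X_i(m)z^{-m},
\]
where $n$ runs over $d_i\ZZ_{>0}$ and $E_i(z)e^\gamma=\epsilon(\alpha_i,\gamma)z^{d_i+\la\alpha_i,\gamma\ra}e^{\alpha_i+\gamma}$. The operator $X_i(m)$ has weight $\alpha_i$ and degree $-m$.

For $\beta=\sum n_i\alpha_i\in Q_+$, take variables $z_{a,i}$ of \emph{color} $i$, with $1\le a\le n_i$. Let $\Lambda_\beta$ be the ring of polynomials in the $z_{a,i}^{d_i}$ that are symmetric in each color. It is generated by the power sums $p_{i,n}=\sum_az_{a,i}^n$ with $n\in d_i\ZZ_{>0}$. Put
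\[
\Delta_\beta=\prod_{i,a}z_{a,i}^{d_i}\ \prod_i\prod_{a<b}(z_{a,i}^{d_i}-z_{b,i}^{d_i})^2\ \prod_{i\ne j}\prod_{a,b}(z_{b,j}^{d_{ij}}-z_{a,i}^{d_{ij}})^{-g_{ij}} .
\]
This function has degree $\la\beta,\beta\ra/2$. Normal ordering the exponentials gives
\begin{equation}\label{corr}
\prod_{i,a}X_i(z_{a,i})\,\one=\Delta_\beta\,\exp\Big(\sum_{i,n}\frac{a_i(-n)}np_{i,n}\Big)e^\beta .
\end{equation}
Here the operators may be taken in any order, with $\Delta_\beta$ expanded in the domain where the variables decrease in modulus from left to right. Operators of the same color commute, and $X_i(z)^2=0$.

\subsection{Quivers and species}\label{species}
An \emph{$\FF_q$-species} $\mathcal S$ of type $C$ consists of the fields $K_i=\FF_{q^{d_i}}$ and, for $i\ne j$, finite $K_j$-$K_i$-bimodules $M_{ij}$ over $\FF_q$ such that
\[
\dim_{\FF_q}M_{ij}+\dim_{\FF_q}M_{ji}=-\la\alpha_i,\alpha_j\ra .
\]
A representation consists of finite-dimensional $K_i$-spaces $U_i$ and $K_j$-linear maps $M_{ij}\otimes_{K_i}U_i\to U_j$. Its dimension is $\sum(\dim_{K_i}U_i)\alpha_i$.

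An automorphism $\sigma$ of a quiver $\Gamma$ is \emph{admissible} if no arrow joins two vertices in one orbit. The powers of $\sigma$ are then admissible too. The \emph{folded datum} $C^\sigma$ has root lattice $Q^\sigma$, its simple roots are the orbit sums, and its $d_i$ are the sizes of the orbits. Let $\mathcal I_\gamma$ be the set of isomorphism classes of indecomposable representations of $\Gamma$ of dimension $\gamma$ over $\overline{\FF}_q$. Let $\Phi$ be the permutation of $\bigsqcup\mathcal I_\gamma$ given by $\sigma$ composed with the Frobenius map.

We use the following form of Galois descent \cite{DD}, \cite{Hub}. The pair $(\Gamma,\sigma)$ defines an $\FF_q$-species of type $C^\sigma$ for every $q$, and every species arises in this way. Its indecomposables $X$ correspond bijectively to the $\Phi$-orbits $O$, and
\begin{equation}\label{descent}
\dim X=\sum_{Y\in O}\dim Y,\qquad q_X=q^{|O|}.
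\end{equation}
The polynomial $I_\beta(q)$ in Theorem~\ref{val} refers to a fixed pair $(\Gamma,\sigma)$.

\section{Principal Subspaces}

\subsection{Correlation functions}
The Lie algebra $\fL$ generated by the $X_i(m)$ acts on $V^{\otimes k}$. There the series $X_i(z)$ acts as
\[
x_i(z)=\sum_{s=1}^k1^{\otimes(s-1)}\otimes X_i(z)\otimes1^{\otimes(k-s)}.
\]
Put $v_k=\one^{\otimes k}$ and $W_k=U(\fL)v_k$. The component $W_{k,\beta,n}$ of weight $\beta$ and degree $n$ is finite-dimensional, and for fixed $\beta$ it vanishes when $n\ll0$. We put $\ch W_k=\sum\dim W_{k,\beta,n}\,y^\beta t^n$. Duals of graded spaces will always be graded duals.

Let $\beta=\beta_1+\cdots+\beta_k$ with $\beta_s\in Q_+$, and let $F_s$ be a function in the variables of $\beta_s$, symmetric in each color. We denote by $F_1*\cdots*F_k$ the sum of the products $\prod_sF_s(Z_s)$ over all partitions of the variables of $\beta$ into labelled sets $Z_1,\dots,Z_k$ of types $\beta_1,\dots,\beta_k$. Let $\mathcal F_{k,\beta}$ be the span of the functions
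\begin{equation}\label{shuffle}
f_1\Delta_{\beta_1}*\cdots*f_k\Delta_{\beta_k},\qquad\beta_1+\cdots+\beta_k=\beta,\quad f_s\in\Lambda_{\beta_s}.
\end{equation}

\begin{lem}\label{dual}
The map sending $\phi$ to the rational function $\la\phi,\prod_{i,a}x_i(z_{a,i})v_k\ra$ is a graded isomorphism $W_{k,\beta}^*\cong\mathcal F_{k,\beta}$.
\end{lem}

\begin{proof}
Expand each $x_i(z_{a,i})$ as a sum over the tensor factors and apply \eqref{corr}. We obtain a rational function which does not depend on the order of the operators. It vanishes only if $\phi$ kills $W_{k,\beta}$. The coefficients of the exponential in \eqref{corr} are nonzero multiples of the monomials in the power sums, and these span $\Lambda_\beta$. Hence the image is $\mathcal F_{k,\beta}$.
\end{proof}

\subsection{Twisted quasi-particles}
As in \cite{G} and \cite{BS}, the \emph{quasi-particles} of color $i$ and charge $n$ are the coefficients of
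\[
x_i(z)^n=\sum_{m\in d_i\ZZ}x_{n\alpha_i}(m)z^{-m}.
\]
A \emph{charge-type} of weight $\beta=\sum n_i\alpha_i$ is a tuple $\mu=(\mu_1,\dots,\mu_l)$, where $\mu_i=(n_{1,i}\ge n_{2,i}\ge\cdots)$ is a partition of $n_i$. Its \emph{dual-charge-type} is the sequence
\[
\beta_s=\sum_i\#\{p:n_{p,i}\ge s\}\,\alpha_i,\qquad s\ge1.
\]
We order partitions lexicographically, and then charge-types lexicographically.

Divide the variables of color $i$ into clusters of sizes $n_{p,i}$. Let $\varphi_\mu$ be the specialization which sets all variables of the cluster $(p,i)$ equal to $u_{p,i}$. Let $\Lambda_\mu$ be the ring of polynomials in the $u_{p,i}^{d_i}$ that are symmetric in clusters of equal color and size. Put
\begin{equation}\label{Dmu}
\Delta_\mu=\prod_{s\ge1}\Delta_{\beta_s}(u_{p,i}:n_{p,i}\ge s).
\end{equation}
Thus $\Delta_\mu$ contains $u_{p,i}^{d_i}$ to the power $n_{p,i}$, and it contains the factor of $\Delta$ belonging to a pair of clusters to the power $\min(n_{p,i},n_{p',j})$.

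Consider monomials
\[
b=\big(\cdots x_{n_{2,l}\alpha_l}(m_{2,l})\,x_{n_{1,l}\alpha_l}(m_{1,l})\big)\cdots\big(\cdots x_{n_{2,1}\alpha_1}(m_{2,1})\,x_{n_{1,1}\alpha_1}(m_{1,1})\big)
\]
of charge-type $\mu$. Under Lemma~\ref{dual}, the pairing $\la F,bv_k\ra$ is the coefficient of $u^b:=\prod u_{p,i}^{-m_{p,i}}$ in the corresponding expansion of $\varphi_\mu F$.

\section{Combinatorial Bases}

\subsection{Relations among twisted quasi-particles}
Let $D=\prod_{i<j}\prod_{a,b}(z_{a,i}^{d_{ij}}-z_{b,j}^{d_{ij}})^{N_{ij}}$. Let $\mathcal G_{k,\beta}$ be the graded space of rational functions $F$ with the following properties.
\begin{itemize}
\item[(R1)] $DF$ is a polynomial in the $z_{a,i}^{d_i}$, symmetric in each color and divisible by $\prod z_{a,i}^{d_i}$.
\item[(R2)] If any number of variables of color $i$ are set equal to $u$, and $w$ is a variable of color $j\ne i$, then the result has a pole of order at most $N_{ij}$ along $u^{d_{ij}}=w^{d_{ij}}$.
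\item[(R3)] $F$ vanishes when $k+1$ variables of one color are equal.
\end{itemize}

We have $\mathcal F_{k,\beta}\subset\mathcal G_{k,\beta}$. Indeed, (R1) is clear. A term of \eqref{shuffle} vanishes when two equal variables of one color lie in the same set $Z_s$, and this gives (R3). In a term which does not vanish, at most one of the variables equal to $u$ lies in the same set as $w$, and this gives (R2).

\begin{lem}\label{div}
Let $F\in\mathcal G_{k,\beta}$, and suppose that $\varphi_\lambda F=0$ for all $\lambda>\mu$. Then $\varphi_\mu F\in\Delta_\mu\Lambda_\mu$.
\end{lem}

\begin{proof}
Put $G=DF$. No specialization kills $D$, so $\varphi_\lambda G=0$ for $\lambda>\mu$. By (R1), $\varphi_\mu G$ is divisible by $\prod u_{p,i}^{d_in_{p,i}}$.

Fix a cluster $(p,i)$. Specialize all colors other than $i$, and also the clusters $(1,i),\dots,(p,i)$. Let $G'$ be the result, and let $w$ be one of the remaining variables of color $i$. Setting $w=u_{p,i}$ is a specialization of charge-type greater than $\mu$, so $G'|_{w=u_{p,i}}=0$. By the symmetry of $G$,
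\[
(n_{p,i}+1)\,\frac{\partial G'}{\partial(w^{d_i})}\Big|_{w=u_{p,i}}=\frac{\partial}{\partial(u_{p,i}^{d_i})}\big(G'|_{w=u_{p,i}}\big)=0 .
\]
So $G'$ is divisible by $(w^{d_i}-u_{p,i}^{d_i})^2$ for every such $w$. Consequently $\varphi_\mu G$ is divisible by $(u_{p',i}^{d_i}-u_{p,i}^{d_i})^{2n_{p',i}}$ for all $p'>p$.

Now take clusters $(p,i)$ and $(p',j)$ with $i\ne j$ and $n_{p,i}\ge n_{p',j}$. Specialize $(p,i)$ first, and apply (R2) to each variable of $(p',j)$. This shows that $\varphi_\mu F$ has a pole of order at most $N_{ij}n_{p',j}$ along $u_{p,i}^{d_{ij}}=u_{p',j}^{d_{ij}}$.

The factors just considered are pairwise coprime, so $\varphi_\mu F/\Delta_\mu$ is a polynomial. It lies in $\Lambda_\mu$, because $\varphi_\mu F$ and $\Delta_\mu$ are both symmetric in clusters of equal color and size.
\end{proof}

\subsection{The basis monomials}
Put
\[
m^0_{p,i}=-d_i(2p-1)n_{p,i}-\sum_{j<i}\la\alpha_i,\alpha_j\ra\sum_{p'}\min(n_{p,i},n_{p',j}).
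\]
Let $B_k$ be the set of monomials $b$ with all $n_{p,i}\le k$ and all $m_{p,i}\in d_i\ZZ$, such that
\[
m_{p,i}\le m^0_{p,i},\qquad m_{p+1,i}\le m_{p,i}-2d_in_{p,i}\ \text{ whenever }n_{p+1,i}=n_{p,i}.
\]
The basis asserted in Theorem~\ref{A} is
\begin{equation}\label{B}
\mathcal B_k=\{bv_k:b\in B_k\}.
\end{equation}

The conditions say that the numbers $\kappa_{p,i}=m^0_{p,i}-m_{p,i}\in d_i\ZZ$ are nonnegative and weakly increase with $p$ among clusters of equal color and size. For $b\in B_k$ of charge-type $\mu$, let $f_b\in\Lambda_\mu$ be the monomial symmetric polynomial containing $\prod u_{p,i}^{\kappa_{p,i}}$. As $b$ varies with $\mu$ fixed, the $f_b$ form a basis of $\Lambda_\mu$, and $\deg(\Delta_\mu f_b)=\deg b$.

Filter $\mathcal G_{k,\beta}$ by the subspaces $\bigcap_{\lambda>\mu}\ker\varphi_\lambda$. For the smallest $\mu$, the map $\varphi_\mu$ is the identity. By (R3), $\varphi_\mu=0$ if some part of $\mu$ exceeds $k$. Lemmas~\ref{dual} and~\ref{div} therefore give
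\begin{equation}\label{upper}
\dim W_{k,\beta,n}\le\dim\mathcal G_{k,\beta,n}\le\#\{b\in B_k\text{ of weight $\beta$ and degree $n$}\}.
\end{equation}

\section{Proof of linear independence}

\begin{lem}\label{lift}
Let $\mu$ be a charge-type of weight $\beta$ with parts at most $k$, and let $f\in\Lambda_\mu$. There is $F\in\mathcal F_{k,\beta}$ such that $\varphi_\mu F=\Delta_\mu f$, and such that $\varphi_\lambda F=0$ unless $\lambda_i\trianglelefteq\mu_i$ in the dominance order for all $i$.
\end{lem}

\begin{proof}
Let $F$ be the function \eqref{shuffle}, where $(\beta_s)$ is the dual-charge-type of $\mu$. Write $\beta_s=\sum_i\beta_{s,i}\alpha_i$. In a term which survives $\varphi_\lambda$, each $Z_s$ contains at most one variable from each cluster of $\lambda$. The first $r$ clusters of color $i$ therefore contain at most
\[
\sum_s\min(r,\beta_{s,i})=n_{1,i}+\cdots+n_{r,i}
\]
variables. This is the dominance condition.

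If $\lambda=\mu$, equality holds for every $r$. This forces $Z_s$ to meet exactly the clusters of size at least $s$. Hence
\[
\varphi_\mu F=\Big(\prod_{p,i}n_{p,i}!\Big)\,\Delta_\mu\prod_sf_s(u_{p,i}:n_{p,i}\ge s).
\]
The products $\prod_sf_s$ span a subalgebra of $\Lambda_\mu$. It contains the power sums over the clusters of color $i$ and size at least $s$, and hence also those over the clusters of color $i$ and size exactly $s$. So it equals $\Lambda_\mu$, and a linear combination of the functions $F$ has the required properties.
\end{proof}

\begin{prop}\label{basis}
The set $\mathcal B_k$ is a basis of $W_k$, and $\mathcal F_{k,\beta}=\mathcal G_{k,\beta}$.
\end{prop}

\begin{proof}
For $b\in B_k$ of charge-type $\mu$, let $F_b$ be a homogeneous function given by Lemma~\ref{lift} with $f=f_b$. Then $\la F_b,b'v_k\ra=0$ if $b'$ has charge-type greater than $\mu$.

Order the monomials in the $u_{p,i}$ lexicographically, comparing first the exponent of the variable which stands furthest to the right in $b$. In the expansion of each binomial factor of $\Delta_\mu$, the smallest monomial is a power of the variable which stands further to the left. So the smallest monomial of $\Delta_\mu$ is $\pm\prod u_{p,i}^{-m^0_{p,i}}$, and that of $\Delta_\mu f_b$ is $\pm u^b$.

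In each weight and degree, the matrix $\la F_b,b'v_k\ra$ is therefore block triangular, with triangular diagonal blocks whose diagonal entries are $\pm1$. Hence $\mathcal B_k$ is linearly independent, and equality holds throughout \eqref{upper}.
\end{proof}

\section{Characters of principal subspaces}

The function $\Delta_\mu$ has degree $\sum_s\la\beta_s,\beta_s\ra/2$, and the Hilbert series of $\Lambda_\mu$ is $\prod_s1/(t)_{\beta_s-\beta_{s+1}}$. So Proposition~\ref{basis} proves \eqref{Psi}. The coefficient of $y^\beta$ in $\Psi_k$ does not depend on $k$ once $k\ge|\beta|$.

\begin{rem}
Consider the folded diagrams of \cite{BS}, with an automorphism of order $v$. Take $d_i=v$ at the fixed nodes, $d_i=1$ at the other nodes, $N_{ij}=1$ on the edges, and $t=q^{1/v}$. Then \eqref{Psi} gives the characters of \cite{BS}. In type $E_6^{(2)}$ the coefficient of $r_1^{(s)}r_2^{(s)}$ there should be read as $-\frac12$, in agreement with the difference conditions of that paper.
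\end{rem}

We need two further descriptions of $\Psi_k$. In the symmetric case, an admissible automorphism $\sigma$ of $\Gamma$ preserves $\epsilon$. It therefore acts on $V$, with $\sigma X_i(z)\sigma^{-1}=X_{\sigma i}(z)$, and hence on $\fL$, $\cL$ and $W_k$.

\begin{prop}\label{twine}
We have $\sum_{\beta\in Q_+^\sigma}y^\beta\tr(\sigma t^{\deg}\mid W_{k,\beta})=\Psi_k(C^\sigma;y,t)$.
\end{prop}

\begin{proof}
The transpose of $\sigma$ acts on $\mathcal F_{k,\beta}$ by permuting the colors. Put $\|\mu\|=\sum n_{p,i}^2$. This quantity is $\sigma$-invariant and strictly increasing for the dominance order. Let $\mathcal F^{(c)}$ be the intersection of the kernels of the $\varphi_\lambda$ with $\|\lambda\|>c$.

The $F_b$ form a basis of $\mathcal F_{k,\beta}$. By Lemma~\ref{lift}, those whose charge-type satisfies $\|\mu\|\le c$ form a basis of $\mathcal F^{(c)}$. Thus the $\varphi_\mu$ give a $\sigma$-equivariant isomorphism
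\[
\mathcal F^{(c)}/\mathcal F^{(c-1)}\cong\bigoplus_{\|\mu\|=c}\Delta_\mu\Lambda_\mu ,
\]
where the parts of $\mu$ are at most $k$.

Only the $\sigma$-invariant $\mu$ contribute to the trace, and these are the charge-types for $C^\sigma$. For such $\mu$, the function $\Delta_\mu$ is invariant because $\sigma$ preserves the arrows. Moreover, $\sigma$ permutes the monomial symmetric basis of $\Lambda_\mu$, and the fixed elements are those with the same exponents at all vertices of each orbit. Their generating function is $\prod_s1/(t)_{\beta_s-\beta_{s+1}}$, formed with $d_i$ equal to the orbit sizes.
\end{proof}

The next computation is Hua's \cite{Hua}, written for species.

\begin{prop}\label{count}
For every $\FF_q$-species of type $C$,
\[
\Psi_\infty(C;y,q^{-1})=\prod_{X\ \mathrm{indecomposable}}\ \prod_{r\ge1}(1-q_X^{-r}y^{\dim X})^{-1}.
\]
\end{prop}

\begin{proof}
We evaluate in two ways the sum
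\[
P=\sum_Y\frac{\#\{f\in\End Y:f\text{ is nilpotent}\}}{|\Aut Y|}\,y^{\dim Y}
\]
over all isomorphism classes of representations.

First fix nilpotent operators of Jordan types $\mu_i$ on the spaces $U_i$, and let $(\beta_s)$ be the dual-charge-type of $\mu$. The centralizer of the $i$-th operator has order $q^{d_i\sum_s\beta_{s,i}^2}$ times the $i$-th factor of $\prod_s(q^{-1})_{\beta_s-\beta_{s+1}}$. The number of maps $M_{ij}\otimes U_i\to U_j$ commuting with the operators is $q^{\dim_{\FF_q}M_{ij}\cdot\sum_s\beta_{s,i}\beta_{s,j}}$. Divide the number of representations by the order of the centralizer and sum over $\mu$. This gives $P=\Psi_\infty(C;y,q^{-1})$.

Next write $Y=\bigoplus X^{m_X}$ with $X$ indecomposable. An endomorphism is nilpotent, or invertible, exactly when its image in $\prod\operatorname{Mat}_{m_X}(\FF_{q_X})$ is. There are $h^{m^2-m}$ nilpotent $m\times m$ matrices over $\FF_h$. Euler's identity gives
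\[
\sum_{m\ge0}\frac{h^{m^2-m}}{|GL_m(\FF_h)|}\,x^m=\prod_{r\ge1}(1-h^{-r}x)^{-1}.
\]
Hence $P$ equals the stated product.
\end{proof}

\section{The Lie algebra of the vertex operators}

\subsection{The limit of large level}

\begin{prop}\label{pbw}
If $k\ge|\beta|$, then $W_{k,\beta}$ has a filtration whose associated graded space is canonically isomorphic to $S(\cL)_\beta$.
\end{prop}

\begin{proof}
Filter $W_k$ by the number of factors from $\fL$ applied to $v_k$. The rule
\[
(\xi_1\one)\cdots(\xi_n\one)\longmapsto\xi_1\cdots\xi_nv_k,\qquad\xi_a\in\fL,
\]
defines a surjection $S^n(\cL)\to\operatorname{gr}_nW_k$. It is well defined because the factors commute modulo shorter products, and because $\xi\one=0$ implies $\xi v_k=0$.

In weight $\beta$ only $n\le|\beta|\le k$ occur. Let $V_+$ be the sum of the $V_\gamma$ with $\gamma>0$, and project onto $V_+^{\otimes n}\otimes\one^{\otimes(k-n)}$ by weights. This projection kills the products of fewer than $n$ factors. It sends $\xi_1\cdots\xi_nv_k$ to
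\[
\sum_{\tau\in S_n}\xi_{\tau(1)}\one\otimes\cdots\otimes\xi_{\tau(n)}\one\otimes\one^{\otimes(k-n)} .
\]
Symmetrization is injective on $S^n(\cL)$, so the surjection is an isomorphism.
\end{proof}

Taking characters completes the proof of Theorem~\ref{A}. By induction on $|\beta|$, the product formula also shows that $\ch\cL_\beta$ is a rational function of $t$, with poles only at $0$ and at roots of unity. We may therefore put $t=q^{-1}$. Proposition~\ref{count} then gives Theorem~\ref{val}(a).

\subsection{The symmetric case}
For the rest of this section all $d_i=1$. Then $V$ is the lattice vertex algebra of $Q$, whose construction does not require the form to be nondegenerate. We have $X_i(z)=zY(e^{\alpha_i},z)$, so that $X_i(m)=e^{\alpha_i}_{(m)}$. On $V_\beta$, with $\beta=\sum n_i\alpha_i$, the translation operator is
\[
\partial=\sum_in_ia_i(-1)+\sum_{i,n}n\,a_i(-n-1)\frac{\partial}{\partial a_i(-n)} .
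\]
We use the standard identities \cite{K3}, valid for $j\ge0$:
\begin{gather*}
[a_{(m)},b_{(n)}]=\sum_{r\ge0}\binom mr(a_{(r)}b)_{(m+n-r)},\qquad a_{(-j-1)}\one=\frac{\partial^ja}{j!},\qquad a_{(j)}\one=0,\\
(a_{(j)}b)_{(n)}=\sum_{r=0}^j(-1)^r\binom jr[a_{(j-r)},b_{(n+r)}].
\end{gather*}
They show that $\fL$ is spanned by the modes of the vectors
\begin{equation}\label{span}
X_{i_1}(r_1)\cdots X_{i_{N-1}}(r_{N-1})\,e^{\alpha_{i_N}},\qquad r_1,\dots,r_{N-1}\ge0 .
\end{equation}
Hence $\cL$ is spanned by these vectors and their derivatives. For $a,b\in\cL$ and $j\ge0$ we have $a_{(j)}b=[a_{(j)},b_{(-1)}]\one\in\cL$. So $\cL$ is the vertex Lie algebra generated by the $e^{\alpha_i}$, and $\fB=\cL/\partial\cL$ is a Lie algebra under $[a,b]=a_{(0)}b$.

The vector \eqref{span} has degree $1-\sum r_a$. Thus $\fB=\bigoplus_{\beta,\,j\ge0}\fB_{\beta,j}$, and each $\fB_\beta$ is finite-dimensional. The part with $j=0$ is the Lie subalgebra generated by the $e^{\alpha_i}$.

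\begin{lem}\label{free}
Let $\beta>0$, and choose $i$ with $n_i\ne0$. Then $\cL_\beta$ is free over $\CC[\partial]$, and the map $\fB_\beta\to V/\partial V$ is injective. Moreover, $\fB_\beta^*$ is a graded quotient ring of $\Lambda_\beta/(p_{i,1})$, with degrees shifted by $\la\beta,\beta\ra/2$.
\end{lem}

\begin{proof}
Put $\eta_{j,n}=n\,\partial/\partial a_j(-n)$. We have $[\eta_{j,n},X_{j'}(z)]=\delta_{jj'}z^nX_j(z)$ and $\eta_{j,n}\one=0$. So $\eta_{j,n}$ preserves $\cL_\beta\subset W_{1,\beta}$, and its transpose acts on $W_{1,\beta}^*=\Delta_\beta\Lambda_\beta$ as multiplication by $p_{j,n}$. Hence the annihilator of $\cL_\beta$ is $\Delta_\beta J$ for an ideal $J\subset\Lambda_\beta$.

On $V_\beta$ we have $[\eta_{i,1},\partial]=n_i\ne0$, and $\eta_{i,1}$ is locally nilpotent. Every subspace $U\subset V_\beta$ stable under both operators therefore decomposes as $\CC[\partial]\otimes(U\cap\ker\eta_{i,1})$. Applying this to $\cL_\beta$ and to $V_\beta$ gives the first two assertions. It also identifies $\fB_\beta$ with $\cL_\beta\cap\ker\eta_{i,1}$, whose dual is $\Lambda_\beta/(J,p_{i,1})$.
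\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
We use the construction of Borcherds \cite{Bo}. In the Lie algebra $V/\partial V$, the classes of $e^{\alpha_i}$, $e^{-\alpha_i}$ and $a_i(-1)\one$ satisfy the Chevalley relations. They also satisfy the Serre relations. Indeed, the weight $\gamma=(N_{ij}+1)\alpha_i+\alpha_j$ has $\la\gamma,\gamma\ra/2=N_{ij}+2>1$, so $V_{\pm\gamma}$ contains no nonzero vector of degree $1$.

By the Gabber--Kac theorem \cite[Theorem 9.11]{K2}, we obtain a $Q$-graded homomorphism from $[\mathfrak g(C),\mathfrak g(C)]$ to $V/\partial V$. It is injective on the span of the simple coroots. A nonzero homogeneous element of minimal height in the kernel on $\mathfrak n$ would commute with all the generators $f_i$. This is impossible by \cite[Lemma 1.5]{K2}. So $\mathfrak n$ embeds in $V/\partial V$, and by Lemma~\ref{free} its image is $\bigoplus_\beta\fB_{\beta,0}$.
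\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
In any vertex algebra, suppose that $x_{(r)}x=0$ for all $r\ge0$, so that the modes of $x$ commute. Write $Y(x,z)=Y_+(z)+Y_-(z)$, where $Y_-(z)=\sum_{r\ge0}x_{(r)}z^{-r-1}$ and $Y_+(z)$ is a power series. By the binomial theorem, for any vector $x'$ and integer $N\ge0$ the following are equivalent:
\begin{itemize}
\item[(i)] $Y_-(z)^nx'$ has a pole of order at most $N$ for all $n\ge1$;
\item[(ii)] $Y(x,z)^nx'$ has a pole of order at most $N$ for all $n\ge1$.
\end{itemize}
For $x=x_i$, $x'=x_j$ and $N=N_{ij}$, condition (i) is the second family of relations in \eqref{pres}. In $V$, condition (ii) holds by \eqref{corr}. So \eqref{pres} holds in $\cL$.

Let $\cL'$ be the vertex Lie algebra defined by \eqref{pres}. It exists as a quotient of a free vertex Lie algebra with prescribed orders of locality \cite{R1}, and it surjects onto $\cL$. Let $U$ be its enveloping vertex algebra. By the Poincar\'e--Birkhoff--Witt theorem, $U\cong S(\cL')$ as graded spaces \cite[\S4.7]{K3}.

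The space $U$ is spanned by products of modes of the $x_i$ applied to the vacuum. So $U_\beta^*$ embeds in a space of rational functions by
\[
\phi\longmapsto\Big\la\phi,\prod_{i,a}z_{a,i}Y(x_i,z_{a,i})\,\one\Big\ra .
\]
These functions satisfy (R1) by locality. By (ii), the fields $Y(x_i,u)^n=Y(x_{i(-1)}^n\one,u)$ and $Y(x_j,w)$ are local of order at most $N_{ij}$, so the functions also satisfy (R2). Condition (R3) is empty for $k\ge|\beta|$. Propositions~\ref{basis} and~\ref{pbw} now give
\[
\dim S(\cL')_{\beta,n}\le\dim\mathcal G_{k,\beta,n}=\dim S(\cL)_{\beta,n}.
\]
The surjection $S(\cL')\to S(\cL)$ is therefore bijective, and $\cL'=\cL$.
\end{proof}

\section{Kac polynomials}

Let $\Gamma$ be a quiver without loops and $\sigma$ an admissible automorphism. For $\beta\in Q_+^\sigma$ with $\beta\ne0$, define
\[
A_\beta(\sigma,q)=\#\{Y\in\mathcal I_\beta:\Phi Y=Y\},\qquad
T_\beta(\sigma,q)=\sum_{j\ge0}q^j\tr(\sigma\mid\fB_{\beta,j}).
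\]
By \eqref{descent}, $A_\beta(1,q)$ is the Kac polynomial $A_\beta(q)$.

\begin{thm}\label{trace}
We have $A_\beta(\sigma,q)=T_\beta(\sigma,q)$.
\end{thm}

\begin{proof}
Write $\gamma^{[n]}=\gamma+\sigma\gamma+\cdots+\sigma^{n-1}\gamma$. We compute $\log\Psi_\infty(C^\sigma;y,q^{-1})$ in two ways.

By Proposition~\ref{count} and \eqref{descent}, it equals
\begin{equation}\label{one}
\sum_O\sum_{r\ge1}\frac{y^{r\dim O}}{r(q^{r|O|}-1)}
=\sum_{n\ge1}\frac1{n(q^n-1)}\sum_{\gamma=\sigma^n\gamma}A_\gamma(\sigma^n,q^n)\,y^{\gamma^{[n]}} .
\end{equation}
Here $\dim O=\sum_{Y\in O}\dim Y$. The equality holds because $\Phi^n$ is the map attached to $(\sigma^n,q^n)$, and its fixed points are the elements of the orbits whose size divides $n$.

By Propositions~\ref{twine} and~\ref{pbw}, $\Psi_\infty(C^\sigma;y,t)$ is the graded trace of $\sigma$ on $S(\cL)$. Its logarithm is
\[
\sum_{n\ge1}\frac1n\sum_{\gamma=\sigma^n\gamma}y^{\gamma^{[n]}}\tr(\sigma^nt^{n\deg}\mid\cL_\gamma).
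\]
The operator $\partial$ commutes with $\sigma$, and it is injective on $\cL_\gamma$ by Lemma~\ref{free}. The last trace is therefore $t^n(1-t^n)^{-1}T_\gamma(\sigma^n,t^{-n})$. At $t=q^{-1}$ we obtain the right side of \eqref{one} with $A$ replaced by $T$.

Now compare the coefficients of $y^\beta$. The terms with $n=1$ are $A_\beta(\sigma,q)/(q-1)$ and $T_\beta(\sigma,q)/(q-1)$. The terms with $n>1$ involve only vectors $\gamma$ of smaller height. The theorem follows by induction on $|\beta|$, for all $\sigma$ and $q$ at once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a) and (d)]
Part (a) is the case $\sigma=1$ of Theorem~\ref{trace}. By (a) and Lemma~\ref{free}, $t^{1-\la\beta,\beta\ra/2}A_\beta(t^{-1})$ is the Hilbert series of a graded quotient of $\Lambda_\beta/(p_{i,1})$. The Hilbert series of the latter ring is $(1-t)/(t)_\beta$. This proves (d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{drin}]
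When $N_{ij}\le1$, the relations \eqref{pres} reduce to $x_{i(r)}x_i=0$ for $r\ge0$, together with $x_{i(r)}x_j=0$ for $r\ge N_{ij}$ and $x_{i(0)}^2x_j=0$. Written in modes, these are the relations of $\mathfrak t$.

In particular, the generating series of $\mathfrak t$ are mutually local. They generate a vertex Lie algebra whose modes span $\mathfrak t$, and by Theorem~\ref{main}(c) this algebra is a quotient of $\cL$. So $\mathfrak t$ is a quotient of the Lie algebra of modes
\[
\cL[\tau^{\pm1}]\big/(\partial+\partial_\tau)\cL[\tau^{\pm1}].
\]
Conversely, the elements $x_i\tau^r$ generate this Lie algebra and satisfy the relations of $\mathfrak t$. The two Lie algebras are therefore isomorphic.

Since $\cL$ is free over $\CC[\partial]$, each vector in a homogeneous basis of $\fB_\beta$ contributes exactly one mode in every degree. Finally, $\dim\fB_\beta=A_\beta(1)$ by Theorem~\ref{main}(a).
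\end{proof}

\begin{proof}[Proof of Theorem~\ref{val}(b)]
Let the species come from $(\Gamma,\sigma)$, so that its type is $C^\sigma$. By \eqref{descent} and Theorem~\ref{trace},
\begin{align*}
\prod_\beta(1-y^\beta)^{-I_\beta(q)}
&=\exp\Big(\sum_{n\ge1}\frac1n\sum_{\gamma=\sigma^n\gamma}T_\gamma(\sigma^n,q^n)\,y^{\gamma^{[n]}}\Big)\\
&=\sum_{\beta\in Q_+^\sigma}\sum_{j\ge0}y^\beta q^j\tr\big(\sigma\mid S(\fB)_{\beta,j}\big).
\end{align*}
This shows that $I_\beta(q)$ is a polynomial in $q$ with rational coefficients. So we may put $q=0$.

By Theorem~\ref{main}(b), the right side becomes the graded trace of $\sigma$ on $S(\mathfrak n)\cong U(\mathfrak n)$, where $\sigma$ permutes the Chevalley generators. For admissible $\sigma$, the trace of $\sigma$ on $U(\mathfrak n)_\beta$ equals the dimension of the weight space $\beta$ in the enveloping algebra of the positive part of $\mathfrak g(C^\sigma)$. This is the twining character formula for Verma modules \cite{FSS}; see also \cite[Theorem 14.4.9]{Lu}. Hence
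\[
\prod_\beta(1-y^\beta)^{-I_\beta(0)}=\prod_\beta(1-y^\beta)^{-\dim\mathfrak g(C^\sigma)_\beta},
\]
and the exponents agree.
\end{proof}

\begin{rem}\label{example}
Take $K_1=\FF_{q^2}$, $K_2=\FF_{q^3}$, $M_{12}=\FF_{q^6}$, $M_{21}=0$ and $\beta=\alpha_1+\alpha_2$. The indecomposables of dimension $\beta$ correspond to the cosets of $K_1^\times K_2^\times$ in $\FF_{q^6}^\times$, and each has $q_X=q$. So
\[
I_\beta(q)=\frac{(q^6-1)(q-1)}{(q^2-1)(q^3-1)}=q^2-q+1
\]
has a negative coefficient, although $\beta$ is indivisible. The series in Theorem~\ref{val}(a) is $I_\beta(q)/(q-1)=q+q^{-1}+q^{-2}+\cdots$. Its coefficients are the dimensions of the spaces $\cL_{\beta,n}$ built from the twisted vertex operators.
\end{rem}

\begin{thebibliography}{FFJMM}

\bibitem[Bo]{Bo} R. Borcherds, Vertex algebras, Kac--Moody algebras, and the Monster, Proc. Nat. Acad. Sci. USA 83 (1986).

\bibitem[BK]{BK} M. Butorac and S. Ko\v zi\'c, Principal subspaces for the affine Lie algebras in types $D$, $E$ and $F$, arXiv:1902.10794.

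\bibitem[BS]{BS} M. Butorac and C. Sadowski, Combinatorial bases of principal subspaces of modules for twisted affine Lie algebras of type $A_{2l-1}^{(2)}$, $D_l^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$, New York J. Math. 25 (2019).

\bibitem[CLM]{CLM} C. Calinescu, J. Lepowsky and A. Milas, Vertex-algebraic structure of principal subspaces of standard $A_2^{(2)}$-modules, I, Internat. J. Math. 25 (2014).

\bibitem[CV]{CV} W. Crawley-Boevey and M. Van den Bergh, Absolutely indecomposable representations and Kac--Moody Lie algebras, Invent. Math. 155 (2004).

\bibitem[Da]{Da} B. Davison, BPS Lie algebras and the less perverse filtration on the preprojective CoHA, arXiv:2007.03289.

\bibitem[DM]{DM} B. Davison and S. Meinhardt, Cohomological Donaldson--Thomas theory of a quiver with potential, and quantum enveloping algebras, Invent. Math. 221 (2020).

\bibitem[DD]{DD} B. Deng and J. Du, Frobenius morphisms and representations of algebras, Trans. Amer. Math. Soc. 358 (2006).

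\bibitem[DX]{DX} B. Deng and J. Xiao, A new approach to Kac's theorem on representations of valued quivers, Math. Z. 245 (2003).

\bibitem[DFR]{DFR} V. Dotsenko, E. Feigin and M. Reineke, Koszul algebras and Donaldson--Thomas invariants, Lett. Math. Phys. 112 (2022).

\bibitem[DoM]{DoM} V. Dotsenko and S. Mozgovoy, DT invariants from vertex algebras, arXiv:2108.10338.

\bibitem[E]{E} B. Enriquez, PBW and duality theorems for quantum groups and quantum current algebras, J. Lie Theory 13 (2003).

\bibitem[FFJMM]{FFJMM} B. Feigin, E. Feigin, M. Jimbo, T. Miwa and E. Mukhin, Fermionic formulas for eigenfunctions of the difference Toda Hamiltonian, Lett. Math. Phys. 88 (2009).

\bibitem[FS]{FS} B. Feigin and A. Stoyanovsky, Quasi-particles models for the representations of Lie algebras and geometry of flag manifold, arXiv:hep-th/9308079.

\bibitem[FSS]{FSS} J. Fuchs, B. Schellekens and C. Schweigert, From Dynkin diagram symmetries to fixed point structures, Comm. Math. Phys. 180 (1996).

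\bibitem[G]{G} G. Georgiev, Combinatorial constructions of modules for infinite-dimensional Lie algebras, I. Principal subspace, J. Pure Appl. Algebra 112 (1996).

\bibitem[Ha]{Ha} T. Hausel, Kac's conjecture from Nakajima quiver varieties, Invent. Math. 181 (2010).

\bibitem[HLR]{HLR} T. Hausel, E. Letellier and F. Rodriguez-Villegas, Positivity for Kac polynomials and DT-invariants of quivers, Ann. of Math. 177 (2013).

\bibitem[Hua]{Hua} J. Hua, Counting representations of quivers over finite fields, J. Algebra 226 (2000).

\bibitem[Hub]{Hub} A. Hubery, Quiver representations respecting a quiver automorphism: a generalisation of a theorem of Kac, J. London Math. Soc. 69 (2004).

\bibitem[K1]{K1} V. Kac, Root systems, representations of quivers and invariant theory, Lecture Notes in Math. 996, Springer, 1983.

\bibitem[K2]{K2} V. Kac, Infinite dimensional Lie algebras, 3rd ed., Cambridge University Press, 1990.

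\bibitem[K3]{K3} V. Kac, Vertex algebras for beginners, 2nd ed., Amer. Math. Soc., 1998.

\bibitem[L]{L} J. Lepowsky, Calculus of twisted vertex operators, Proc. Nat. Acad. Sci. USA 82 (1985).

\bibitem[Lu]{Lu} G. Lusztig, Introduction to quantum groups, Birkh\"auser, 1993.

\bibitem[MN]{MN} K. McGerty and T. Nevins, Kirwan surjectivity for quiver varieties, Invent. Math. 212 (2018).

\bibitem[MP]{MP} A. Milas and M. Penn, Lattice vertex algebras and combinatorial bases: general case and $\mathcal W$-algebras, New York J. Math. 18 (2012).

\bibitem[MRY]{MRY} R. Moody, S. Eswara Rao and T. Yokonuma, Toroidal Lie algebras and vertex representations, Geom. Dedicata 35 (1990).

\bibitem[Mo]{Mo} S. Mozgovoy, Fermionic forms and quiver varieties, arXiv:math/0610084.

\bibitem[PSW]{PSW} M. Penn, C. Sadowski and G. Webb, Principal subspaces of twisted modules for certain lattice vertex operator algebras, Internat. J. Math. 30 (2019).

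\bibitem[R1]{R1} M. Roitman, On free conformal and vertex algebras, J. Algebra 217 (1999).

\bibitem[R2]{R2} M. Roitman, Combinatorics of free vertex algebras, J. Algebra 255 (2002).

\bibitem[T]{T} R. Takenaka, Vertex algebraic construction of modules for twisted affine Lie algebras of type $A_{2l}^{(2)}$, arXiv:2205.05271.

\end{thebibliography}

\end{document}
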